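\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E\,}
\newcommand{\Prob}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\mP}{\mathcal P}
\newcommand{\mK}{\mathcal K}
\newcommand{\mT}{\mathcal T}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

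\title[Non-stationary stability of Lyapunov exponents]{Stability of Lyapunov exponents under non-stationary perturbations of random matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lyapunov exponents of every compactly supported distribution on $\GL(d,\R)$ are stable under arbitrary small time-dependent perturbations. This extends the continuity theorem of Avila, Eskin and Viana from iid matrices to independent ones, and gives a short new proof of it. We also obtain a Law of Large Numbers for slowly varying distributions, and an avalanche principle whose hypotheses are needed only with high probability and at a single scale. No irreducibility is assumed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}

The Law of Large Numbers (LLN) for real random variables is a robust statement. If independent, uniformly bounded random variables all have laws close to a given one, then their averages are eventually close to its mean, however the laws change from one step to the next. We study the corresponding question for products of matrices.

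Let $\mP$ be the space of compactly supported probability measures on $\GL(d,\R)$, $d\ge2$. For $\mu,\mu'\in\mP$, let $\dist(\mu,\mu')$ be the Wasserstein $1$-distance between the measures plus the Hausdorff distance between their supports, both taken with respect to the operator norm. Denote by $s_1(A)\ge\dots\ge s_d(A)$ the singular values of a matrix $A$. For iid matrices, the LLN takes the following form.

\begin{theorem}[Furstenberg, Kesten \cite{FKe}]\label{t:FK}
Let $A_i$ be independent with law $\mu\in\mP$. There are numbers $\lambda_1(\mu)\ge\dots\ge\lambda_d(\mu)$, the Lyapunov exponents, such that $\frac1n\log s_r(A_n\cdots A_1)\to\lambda_r(\mu)$ almost surely and in $L^1$.
\end{theorem}

Even within the iid class, robustness of these limits is a difficult problem. Furstenberg and Kifer \cite{FKi} and Hennion \cite{He} proved that $\lambda_1$ is continuous at irreducible measures, and Kifer \cite{Ki} showed that in general weak convergence of the measures is not enough. The reducible case was settled by Bocker-Neto and Viana \cite{BV} for $d=2$, and then in all dimensions:

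\begin{theorem}[Avila, Eskin, Viana \cite{AEV}]\label{t:AEV}
The functions $\lambda_r:\mP\to\R$ are continuous.
\end{theorem}

Moduli of continuity at simple exponents were obtained in \cite{TV,Ba}, and limit theorems for iid products with a simple top exponent in \cite{AG,BM}.

A theory of products of independent, not identically distributed matrices has appeared only recently. Exponential growth was established by Goldsheid \cite{Go}, the LLN by Gorodetski and Kleptsyn \cite{GK}, and the Central Limit Theorem for $\mathrm{SL}(2,\R)$ by Gorodetski, Kleptsyn and Monakov \cite{GKM}; see also \cite{Ha}. The authors of \cite{GKM} suggest that much of the theory of random walks on groups should survive the loss of stationarity. The limit theorems of \cite{GK,GKM} assume that the distributions are uniformly non-degenerate: no measure on the projective space, and no finite union of subspaces, has a deterministic image. Those of \cite{Ha} rest on a contraction condition. The results on random perturbations in \cite{LY,FGQ,BDQ} concern absolutely continuous noise.

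Here we make no assumption of this kind. The main difficulty is that the distributions may then be tuned, at different times and with arbitrary precision, so that two long parts of the product cancel each other. Such cancellations do occur (Example~\ref{ex:as}), and we have to show that their total effect is small.

\subsection{Preliminaries and main results}

Given a sequence $\mu_1,\mu_2,\ldots\in\mP$, let $A_i$ be independent matrices with laws $\mu_i$, and put
\[
T_{(a,a']}=A_{a'}\cdots A_{a+1},\qquad T_n=T_{(0,n]},\qquad L_{(a,a']}=\E\log\|T_{(a,a']}\|.
\]
Our main result is the non-stationary version of Theorem~\ref{t:AEV}.

\begin{theorem}\label{t:main}
For every $\mu\in\mP$ and $\delta>0$ there are $\eps>0$ and $n_0$ with the following property. If $\dist(\mu_i,\mu)<\eps$ for all $i$, then
\[
\E\Bigl|\frac1n\log s_r(T_n)-\lambda_r(\mu)\Bigr|\le\delta\qquad\text{for all } n\ge n_0,\ r=1,\dots,d.
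\]
In particular, if $\mu_i\to\mu$ in $\mP$, then $\frac1n\log s_r(T_n)\to\lambda_r(\mu)$ in $L^1$.
\end{theorem}

The case of a constant sequence $(\mu_i)$ is Theorem~\ref{t:AEV}, which is not used in the proof. The distributions may also travel a long way, provided that they do so slowly.

\begin{theorem}\label{t:slow}
Let $1\le r<d$, and let $\mK\subset\mP$ be a compact set on which $\lambda_r>\lambda_{r+1}$. For every $\delta>0$ there are $\eps>0$ and $n_0$ such that if $\mu_i\in\mK$ and $\dist(\mu_i,\mu_{i+1})<\eps$ for all $i$, then for $n\ge n_0$
\[
\E\Bigl|\,\sum_{l=1}^r\log s_l(T_n)-\sum_{i=1}^n\sum_{l=1}^r\lambda_l(\mu_i)\Bigr|\le\delta n .
\]
\end{theorem}

For instance, if $\mu(t)$, $t\in[0,1]$, is a continuous path of measures with a simple top exponent and $A_i$ has law $\mu(i/n)$, then $\frac1n\log\|T_n\|\to\int_0^1\lambda_1(\mu(t))\,dt$ in $L^1$.

Theorem~\ref{t:main} is a consequence of a statement about sequences that need not be close to a constant one. For $b\ge1$, let $\mP_b\subset\mP$ consist of the measures supported on $\{A:\|A^{\pm1}\|\le e^b\}$.

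\begin{defi}
A set $\mT\subset\mP_b$ is \emph{tame} if for every $k$ there is $c_k>0$ such that
\[
\mu\Bigl\{A:\ |P(A)|\ge c_k\max_{\supp\mu}|P|\Bigr\}\ge c_k
\]
for all $\mu\in\mT$ and all polynomials $P$ of degree at most $k$ in the entries of $A$.
\end{defi}

Every finite subset of $\mP$ is tame, because the $L^2(\mu)$-norm and the supremum norm are equivalent on the finite-dimensional space of restrictions of such polynomials to $\supp\mu$. For the same reason, the laws in $\mP_b$ of $F(\zeta)$ form a tame set when $\zeta$ is a fixed bounded random vector and $F$ ranges over the polynomial maps of a given degree. Another example is the set of all atomic measures in $\mP_b$ whose weights are at least a given $p>0$.

\begin{theorem}[Avalanche principle in probability]\label{t:AP}
Let $\mT$ be tame and $\delta\in(0,1)$. There are $\beta>0$, $K_0$, $C$, and for each $K\ge K_0$ a number $\eps>0$, such that the following holds. Suppose that $\dist(\mu_i,\mT)<\eps$ for all $i$, and put $W_j=T_{((j-1)K,jK]}$. Suppose that for each $j<m$, with probability at least $1-\beta$,
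\begin{equation}\label{e:AP}
s_1(W_j)\ge e^{3\delta K}s_2(W_j)\quad\text{and}\quad \|W_{j+1}W_j\|\ge e^{-\delta K}\|W_{j+1}\|\,\|W_j\|.
\end{equation}
Then
\[
\E\log\|W_m\cdots W_1\|\ge\sum_{j=1}^m\E\log\|W_j\|-2\delta Km-CK .
\]
\end{theorem}

The avalanche principle of Goldstein and Schlag \cite{GS} (see \cite{DK} for general $d$) requires conditions like \eqref{e:AP} for every $j$. A union bound therefore makes it applicable only for $m\ll1/\beta$. In Theorem~\ref{t:AP} the number $m$ is arbitrary, and a positive proportion of the blocks may violate \eqref{e:AP}. This leads to a necessary and sufficient condition for a stable LLN.

\begin{theorem}\label{t:crit}
Let $(\mu_i)$ be a sequence in a tame set. Assume that for some $\gamma>0$
\begin{equation}\label{e:gap}
\sup_a\Prob\bigl(s_1(T_{(a,a+K]})<e^{\gamma K}s_2(T_{(a,a+K]})\bigr)\to0,\qquad K\to\infty,
\end{equation}
and put $R(K)=\sup_a\bigl(L_{(a,a+K]}+L_{(a+K,a+2K]}-L_{(a,a+2K]}\bigr)$. The following are equivalent.
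\begin{enumerate}[\rm(i)]
\item $\liminf_{K\to\infty}R(K)/K=0$.
\item For every $\delta>0$ there are $\eps>0$ and $n_0$ such that the products $T'$ associated with any sequence $(\mu_i')$ with $\dist(\mu_i',\mu_i)<\eps$ satisfy
\[
\E\bigl|\log\|T'_{(a,a+n]}\|-L_{(a,a+n]}\bigr|\le\delta n\qquad\text{for all } a\ge0,\ n\ge n_0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item In Theorem~\ref{t:main}, convergence in $L^1$ cannot be replaced by almost sure convergence. The gap assumption in Theorem~\ref{t:slow} and tameness in Theorem~\ref{t:AP} cannot be omitted. See Section~\ref{s:examples}.
\item All the bounds are uniform over the admissible sequences. They therefore remain valid when the sequence of laws is itself random and the matrices are conditionally independent given it. This covers products in an arbitrary random environment.
\item We do not obtain an explicit dependence of $\eps$ on $\delta$.
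\end{enumerate}
\end{remark}

\subsection{Notations and plan of the proof}

We write $|\cdot|$ for the standard Euclidean norm. For a vector $y\ne0$ and a hyperplane $H$, put $\rho(y,H)=\dist(y,H)/|y|$. A \emph{cone} is any non-empty subset of $\R^d\setminus\{0\}$ invariant under multiplication by non-zero scalars; it need not be convex. The support of the law of a random matrix $W$ is denoted by $\supp W$.

Two elementary facts will be used several times. First, a small neighborhood of $\mP_b$ lies in $\mP_{b+1}$. If $K$ is fixed and two $K$-tuples of measures in $\mP_b$ are $\eps$-close, then the corresponding products $W,W'$ can be coupled so that $\E\|W-W'\|\le Ke^{bK}\eps$, and their supports are at Hausdorff distance at most $Ke^{bK}\eps$. We call this \emph{the coupling estimate}. Second, let $W_1,\dots,W_m$ be independent with $\|W_j^{\pm1}\|\le e^{bK}$, and put $S=\sum_j\E\log\|W_j\|$. Since $\log\|W_m\cdots W_1\|\le\sum_j\log\|W_j\|$,
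\begin{equation}\label{e:L1}
\E\bigl|\log\|W_m\cdots W_1\|-S\bigr|\le\bigl(S-\E\log\|W_m\cdots W_1\|\bigr)+bK\sqrt m .
\end{equation}
So only lower bounds for expectations are needed.

These bounds come from a cone criterion, proved in Section~\ref{s:potential}, in which the cones are preserved only with high probability. A vector that leaves the cones may be contracted for an arbitrarily long time. To account for this loss, we measure the current vector in all Euclidean norms at once and penalize each norm by a small multiple of its log-determinant. If a rare outcome of the next block causes a large loss, then a definite proportion of the outcomes allow a comparable gain in the determinant. This gain pays for the loss.

The passage from one rare outcome to a definite proportion of outcomes is Proposition~\ref{p:avoid}, whose proof is postponed to Section~\ref{s:avoid}. In Section~\ref{s:main} we prove Theorems~\ref{t:AP}, \ref{t:crit} and~\ref{t:main}, in this order. Theorem~\ref{t:slow} is proved in Section~\ref{s:slow}.

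The idea that the random dynamics must split any mass concentrated near a repelling subspace goes back to \cite{BV,AEV}. In \cite{AEV} it is carried out with stationary couplings and Margulis functions, which we do not use. Optimizing over Euclidean norms with a log-determinant term is familiar from the work of Tyler \cite{Ty} and Forster \cite{Fo}. We also borrow $\eps$-nets \cite{HW}, conformal decompositions \cite{Ro}, and a variant of floating bodies \cite{SW}.

\section{A cone criterion in probability}\label{s:potential}

\subsection{Preliminaries and statements}

Fix $\eta\in(0,\frac1{2d}]$. For a Euclidean norm $q(x)=|Bx|$, put $\omega(q)=\log|\det B|$. Then $\omega(q\circ W)=\omega(q)+\log|\det W|$, and simultaneous diagonalization shows that
\begin{equation}\label{e:omega}
\omega(q')-\omega(q)\ge\log\max_{y\ne0}\frac{q'(y)}{q(y)}\qquad\text{if } q'\ge q .
\end{equation}
For any norm $q$, a cone $\mC$, and a random vector $\xi$ with $\log|\xi|$ bounded, put
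\[
h_{\mC}(q)=\inf_{z\in\mC}\log\frac{q(z)}{|z|},\qquad G_\xi(q)=\E\log q(\xi).
\]
Define the \emph{potential}
\[
\Phi(\xi,\mC)=\inf_q\bigl\{G_\xi(q)-\eta\,\omega(q)-(1-d\eta)h_{\mC}(q)\bigr\},
\]
where $q$ runs over the Euclidean norms. The expression in braces does not change when $q$ is multiplied by a constant.

For $t\ge1$, let $q^{[t]}(x)=\inf\{q(x_1)+t|x_2|:\ x_1+x_2=x\}$. This is the largest norm that does not exceed either $q$ or $t|\cdot|$.

\begin{lemma}\label{l:ball}
If $q\ge|\cdot|$ on a cone $\mC$ that contains the ball of radius $|x|/t$ around $x$, then $q^{[t]}(x)\ge|x|$.
\end{lemma}

\begin{proof}
Let $x=x_1+x_2$. Either $t|x_2|\ge|x|$, or $x_1\in\mC$ and $q(x_1)+t|x_2|\ge|x_1|+|x_2|\ge|x|$.
\end{proof}

\begin{defi}
Let $W$ be a random matrix whose law belongs to $\mP$.
\begin{itemize}
\item $W$ satisfies the \emph{cone condition} $\mathbf C(\mC,\mC',\beta,\Lambda)$ if for every $z\in\mC$ and every norm $q$ such that $q\ge|\cdot|$ on $\mC'$,
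\[
\Prob\bigl(q^{[e^\Lambda]}(Wz)<|z|\bigr)\le\beta .
\]
\item $W$ satisfies the \emph{avoidance condition} $\mathbf A(M,c,\Lambda)$ if for every $W_0\in\supp W$, every $z\ne0$, and any hyperplanes $H_1,\dots,H_M$ (not necessarily distinct) with $\rho(z,H_k)\ge e^{-2\Lambda}$ for all $k$,
\[
\Prob\bigl(\rho(W^{-1}W_0z,H_k)\ge e^{-\Lambda/c}\text{ for all }k\bigr)\ge c .
\]
\end{itemize}
\end{defi}

By Lemma~\ref{l:ball}, the cone condition holds if each $z\in\mC$ is, with probability at least $1-\beta$, mapped well inside $\mC'$ without being shortened. The avoidance condition involves only directions, so it is unaffected when $W$ is multiplied by a positive continuous function of $W$.

\begin{prop}\label{p:step}
There are $M$ and $\Lambda_0$, depending only on $d$ and $\eta$, with the following property. Let $c\in(0,1)$, $\beta_0=\eta c/(8M)$ and $\Lambda\ge\Lambda_0$. Suppose that $\|W^{\pm1}\|\le e^\Lambda$ and that $W$ satisfies $\mathbf A(M,c,\Lambda)$ and $\mathbf C(\mC,\mC',\beta_0,\Lambda)$. Then for every $\xi$ independent of $W$,
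\[
\Phi(W\xi,\mC')\ge\Phi(\xi,\mC)-(d+3)\eta\Lambda .
\]
\end{prop}

\begin{coro}\label{c:cone}
Let $W_1,\dots,W_m$ be independent, and let each $W_j$ satisfy the assumptions of Proposition~\ref{p:step} with parameters $c_j,\Lambda_j$ and cones $\mC_j,\mC_{j+1}$. Then
\[
\E\log\|W_m\cdots W_1\|\ge-C_d-(d+3)\eta\sum_j\Lambda_j,
\]
where $C_d$ depends only on $d$.
\end{coro}

\begin{proof}
Let $\xi$ be uniformly distributed on the unit sphere and independent of the matrices. For $q(x)=|Bx|$ we have $G_\xi(q)\ge\log\|B\|-C_d$, $\omega(q)\le d\log\|B\|$ and $h_{\mC_1}(q)\le\log\|B\|$. Hence $\Phi(\xi,\mC_1)\ge-C_d$. Taking $q=|\cdot|$ gives $\Phi(W_m\cdots W_1\xi,\mC_{m+1})\le\E\log\|W_m\cdots W_1\|$. Now apply Proposition~\ref{p:step} $m$ times.
\end{proof}

In our setting, the avoidance condition is supplied by the next statement, which is proved in Section~\ref{s:avoid}.

\begin{prop}\label{p:avoid}
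Let $\mT\subset\mP_b$ be tame and $M\ge1$. There is $c\in(0,1)$ such that for every $K\ge1$ there is $\eps>0$ with the following property: if $\dist(\mu_i,\mT)<\eps$ for $i\le K$, then $T_K$ satisfies $\mathbf A(M,c,3bK)$.
\end{prop}

It is essential that $c$ does not depend on $K$.

\subsection{Reduction to finitely many vectors}

Fix $\xi$ and $\mC$ with $\Phi:=\Phi(\xi,\mC)>-\infty$, and put $\kappa=\eta/6$. We use the $\eps$-net theorem of Haussler and Welzl \cite{HW}, see \cite[Theorem~10.2.4]{Ma}. It states that for a probability measure and a family of measurable sets of Vapnik--Chervonenkis dimension at most $k$, there is a finite set, of size bounded in terms of $k$ and $\kappa$, that meets every member of the family of measure at least $\kappa$.

The sets $\{Q>0\}$, where $Q$ is a quadratic form, have Vapnik--Chervonenkis dimension at most $d(d+1)/2$. Hence there is a set $X\subset\R^d\setminus\{0\}$ of at most $m_0=m_0(d,\eta)$ vectors such that, for every quadratic form $Q$,
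\begin{equation}\label{e:net}
Q\le0\text{ on }X\quad\Longrightarrow\quad\Prob(Q(\xi)>0)<\kappa .
\end{equation}
We may assume that $X$ contains a basis. For a norm $q$, define
\[
q^X(y)=\min\Bigl\{\sum_{x\in X}|c_x|\,q(x):\ \sum_{x\in X}c_xx=y\Bigr\},\qquad g(q)=\log\max_{y\ne0}\frac{q^X(y)}{q(y)} .
\]
Then $q^X$ is a norm, $q^X\ge q$, and $q^X=q$ on $X$. In particular, $g(q)\ge0$. The inequality that defines $\Phi$ can be improved by passing from $q$ to $q^X$.

\begin{lemma}\label{l:improve}
For every Euclidean norm $q$,
\[
G_\xi(q)-\eta\,\omega(q)\ge\Phi+(1-d\eta)h_{\mC}(q^X)+\frac\eta2\,g(q)+\log\kappa .
\]
\end{lemma}

\begin{proof}
We construct Euclidean norms $q=q_0\le q_1\le\cdots$, stopping as soon as $q_i\ge\kappa q^X$. Suppose that $q_i(y)<\kappa q^X(y)$ for some $y$. Take a linear functional that is bounded by $q^X$ and equals $q^X(y)$ at $y$. Its norm with respect to $q_i$ exceeds $1/\kappa$. Dividing by this norm, we obtain a functional $f$ of $q_i$-norm one such that $|f|\le\kappa q^X\le\kappa q_i$ on $X$. By \eqref{e:net}, $\Prob(|f(\xi)|>\kappa q_i(\xi))<\kappa$. Put $q_{i+1}^2=q_i^2+f^2$. Then
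\[
\omega(q_{i+1})-\omega(q_i)=\frac{\log2}2,\qquad
G_\xi(q_{i+1})-G_\xi(q_i)\le\frac12\,\E\frac{f(\xi)^2}{q_i(\xi)^2}\le\frac{\kappa^2+\kappa}2\le\frac\eta2\cdot\frac{\log2}2 .
\]
Summing these inequalities and using the definition of $\Phi$, we get
\begin{align*}
G_\xi(q)-\eta\,\omega(q)&\ge G_\xi(q_i)-\eta\,\omega(q_i)+\tfrac\eta2\bigl(\omega(q_i)-\omega(q)\bigr)\\
&\ge\Phi+(1-d\eta)h_{\mC}(q_i)+\tfrac\eta2\bigl(\omega(q_i)-\omega(q)\bigr).
\end{align*}
Since $h_{\mC}(q_i)\ge h_{\mC}(q)$, the last expression grows at least linearly in $i$, so the construction stops. At the final step, $h_{\mC}(q_i)\ge h_{\mC}(q^X)+\log\kappa$, and $\omega(q_i)-\omega(q)\ge g(q)+\log\kappa$ by \eqref{e:omega}. It remains to note that $1-d\eta+\eta/2\le1$.
\end{proof}

The vectors of $X$ may be almost linearly dependent, so a representation $y=\sum c_xx$ may involve large cancellations. The next lemma removes them for all norms at once.

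\begin{lemma}\label{l:circuits}
There is a set $Z$ of at most $2^{m_0+d}$ unit vectors, depending only on $X$, such that for every norm $q$ every $y\in\R^d$ can be written as $y=\sum_{z\in Z}t_zz$ with
\[
\sum_z|t_z|\le\sqrt d\,|y|,\qquad\sum_z|t_z|\,q(z)\le q^X(y).
\]
\end{lemma}

\begin{proof}
Consider the subspace $V=\{(c,y)\in\R^X\times\R^d:\ y=\sum c_xx\}$. There are at most $2^{m_0+d}$ lines that are intersections of $V$ with coordinate subspaces. Project them to $\R^d$, and let $Z$ contain one unit vector from each non-zero projection.

Let $(c,y)\in V$ realize the minimum in the definition of $q^X(y)$. The intersection of $V$ with a closed orthant containing $(c,y)$ is a pointed polyhedral cone. Hence $(c,y)=\sum_j(c^j,y^j)$, where the summands lie on its extreme rays. Each such ray is contained in one of the lines above, so each $y^j$ is a multiple of a vector from $Z$. Within an orthant the absolute values of coordinates add up. Therefore
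\[
\sum_j|y^j|\le\sum_j\|y^j\|_{\ell^1}=\|y\|_{\ell^1}\le\sqrt d\,|y|,\qquad
\sum_jq(y^j)\le\sum_{j,x}|c^j_x|\,q(x)=q^X(y).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p:step}}

We may assume that $\Phi=\Phi(\xi,\mC)>-\infty$. Take $X$ and $Z$ as above and put
\[
M=\bigl(\lceil2/\eta\rceil+3\bigr)^{2^{m_0+d}} .
\]
Choose $\Lambda_0$ so large that $\eta\Lambda_0\ge1+\log(4\sqrt d)+\log(12/\eta)$. Fix a Euclidean norm $q$, normalized by $h_{\mC'}(q)=0$. We have to show that
\begin{equation}\label{e:goal}
G_{W\xi}(q)-\eta\,\omega(q)\ge\Phi-(d+3)\eta\Lambda .
\end{equation}
Write $q_W=q\circ W$, and let $p=q^{[e^\Lambda]}$.

\smallskip
\noindent\textbf{Step 1: finitely many types of outcomes.}
Put $\tau=e^{-\Lambda/c}/(2\sqrt d)$, and call \emph{levels} the number $\tau$ and the numbers $e^{i\eta\Lambda}$, $i=-1,0,\dots,\lceil2/\eta\rceil$. For $z\in Z$ we have $p(Wz)\le e^{2\Lambda}$. Let $\sigma_z$ be the smallest level that is at least $p(Wz)$, and call $\sigma=(\sigma_z)_{z\in Z}$ the \emph{type} of $W$. There are at most $M$ types. Since $p\le q$ and all levels are at most $e^{3\Lambda}$,
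\[
\sigma_z\le e^{\eta\Lambda}q_W(z)+e^{-\eta\Lambda},\qquad\sigma_z\le\tau^{-1}e^{3\Lambda}q_W(z)+\tau .
\]
Let $p_\sigma$ be the largest norm such that $p_\sigma\le e^{2\Lambda}|\cdot|$ and $p_\sigma(z)\le\sigma_z$ for all $z\in Z$. If $W$ has type $\sigma$, then $p\circ W\le p_\sigma$. Moreover, Lemma~\ref{l:circuits}, applied to $q_W$, gives for all $y$
\begin{align}
p_\sigma(y)&\le e^{\eta\Lambda}q_W^X(y)+\sqrt d\,e^{-\eta\Lambda}|y|,\label{e:type1}\\
p_\sigma(y)&\le\tau^{-1}e^{3\Lambda}q_W^X(y)+\tfrac12e^{-\Lambda/c}|y| .\label{e:type2}
\end{align}

\smallskip
\noindent\textbf{Step 2: the loss.}
Call a type $\sigma$ \emph{good} if $p_\sigma\ge|\cdot|$ on $\mC$. If $\sigma$ is not good, there is a single vector $z\in\mC$ such that $p(Wz)\le p_\sigma(z)<|z|$ for all $W$ of type $\sigma$. By the cone condition, this type has probability at most $\beta_0$. Thus the type of $W$ is good with probability at least $1-M\beta_0=1-\eta c/8$. In that case $h_{\mC}(q_W^X)\ge-\eta\Lambda-\log2$ by \eqref{e:type1}.

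For the remaining outcomes we use the worst possible loss,
\[
\Delta=\max\Bigl\{0,\ -\inf_{W_0\in\supp W}h_{\mC}(q_{W_0})\Bigr\} .
\]
It is finite, although it is not bounded uniformly in $q$. We always have $h_{\mC}(q_W^X)\ge h_{\mC}(q_W)\ge-\Delta$, and hence
\begin{equation}\label{e:loss}
(1-d\eta)\,\E h_{\mC}(q_W^X)\ge-\eta\Lambda-\log2-\frac{\eta c}8\,\Delta .
\end{equation}

\smallskip
\noindent\textbf{Step 3: the gain.}
We claim that
\begin{equation}\label{e:gain}
\E g(q_W)\ge\frac c2\,\max\{0,\ \Delta-8\Lambda/c\} .
\end{equation}
We may assume that $\Delta>0$. Choose $W_0\in\supp W$ and a unit vector $z_0\in\mC$ with $q(W_0z_0)\le e^{1-\Delta}$. For each good type $\sigma$, take a linear functional $f_\sigma$ with $|f_\sigma|\le p_\sigma$ and $f_\sigma(z_0)=p_\sigma(z_0)\ge1$. Then $1\le\|f_\sigma\|\le e^{2\Lambda}$ and $\rho(z_0,\ker f_\sigma)\ge e^{-2\Lambda}$.

Apply the avoidance condition to the hyperplanes $\ker f_\sigma$. With probability at least $c$, the vector $y=W^{-1}W_0z_0$ satisfies
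\[
p_\sigma(y)\ge|f_\sigma(y)|\ge e^{-\Lambda/c}|y|\qquad\text{for all good }\sigma .
\]
With probability at least $c/2$, this happens and the type of $W$ is good. On that event, \eqref{e:type2} and the bound $|y|\ge e^{-2\Lambda}$ give
\[
q_W^X(y)\ge\frac{e^{-5\Lambda-2\Lambda/c}}{4\sqrt d},\qquad\text{while}\qquad q_W(y)=q(W_0z_0)\le e^{1-\Delta} .
\]
So $g(q_W)\ge\Delta-8\Lambda/c$ on this event. Since $g\ge0$ everywhere, \eqref{e:gain} follows.

\smallskip
\noindent\textbf{Step 4: the balance.}
Apply Lemma~\ref{l:improve} to $q_W$ and take the expectation over $W$. By \eqref{e:loss} and \eqref{e:gain},
\begin{align*}
\E\bigl[G_\xi(q_W)-\eta\,\omega(q_W)\bigr]
&\ge\Phi-\eta\Lambda-\log\frac{12}\eta-\frac{\eta c}8\,\Delta+\frac{\eta c}4\max\{0,\ \Delta-8\Lambda/c\}\\
&\ge\Phi-3\eta\Lambda .
\end{align*}
By independence, $\E G_\xi(q_W)=G_{W\xi}(q)$. Also, $\omega(q_W)\ge\omega(q)-d\Lambda$. This proves \eqref{e:goal}.\qed

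\section{Proof of the main result}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:AP}]
Choose $b$ such that a neighborhood of $\mT$ lies in $\mP_b$, and put $\eta=\delta/(6b(d+3))$. Take $M$ from Proposition~\ref{p:step}, then $c$ from Proposition~\ref{p:avoid}, and put $\beta=\beta_0^2/4$, where $\beta_0=\eta c/(8M)$. None of these numbers depends on $K$. Let $K$ be large, let $\eps$ be given by Proposition~\ref{p:avoid} and be small enough that all $\mu_i\in\mP_b$, and put
\[
\Lambda=3bK,\qquad\theta=\tfrac14e^{-\delta K},\qquad\overline W_j=W_j/\|W_j\| .
\]
The matrices $\theta^{-1}\overline W_j$ and their inverses have norm at most $e^\Lambda$, and $\theta^{-1}\overline W_j$ satisfies $\mathbf A(M,c,\Lambda)$. We check the cone condition for the sets
\[
\mC_j=\bigl\{z\ne0:\ \Prob(|\overline W_jz|<\theta|z|)\le\sqrt\beta\bigr\} .
\]

Let $j<m$. If the first inequality in \eqref{e:AP} holds, then $\overline W_j=u_jv_j^T+N_j$ with unit vectors $u_j,v_j$ and $\|N_j\|\le e^{-3\delta K}$. If both inequalities hold, then
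\[
|\overline W_{j+1}u_j|\ge e^{-\delta K}-e^{-3\delta K}\ge3\theta .
\]
Call a value of $W_j$ \emph{regular} if the conditional probability of \eqref{e:AP}, given this value, is at least $1-\sqrt\beta$. By Markov's inequality, $W_j$ is regular with probability at least $1-\sqrt\beta$. Since $W_{j+1}$ is independent of $W_j$, for a regular value the balls of radius $\theta$ around $\pm u_j$ are contained in $\mC_{j+1}$. In particular, $\mC_2,\dots,\mC_m$ are non-empty, so they are cones.

Now let $2\le j<m$, and let $z\in\mC_j$ be a unit vector. With probability at least $1-2\sqrt\beta=1-\beta_0$, the matrix $W_j$ is regular and $|\overline W_jz|\ge\theta$. In that case the unit vector in the direction of $W_jz$ lies within $2e^{-3\delta K}/\theta=8e^{-2\delta K}$ of $u_j$ or $-u_j$. For large $K$, its $e^{-\Lambda}$-neighborhood is therefore contained in $\mC_{j+1}$. By Lemma~\ref{l:ball}, $\theta^{-1}\overline W_j$ satisfies $\mathbf C(\mC_j,\mC_{j+1},\beta_0,\Lambda)$.

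Since $(d+3)\eta\Lambda=\delta K/2$ and $\log\theta\ge-3\delta K/2$ for large $K$, Corollary~\ref{c:cone} gives
\[
\E\log\|W_{m-1}\cdots W_2\|\ge\sum_{j=2}^{m-1}\bigl(\E\log\|W_j\|-2\delta K\bigr)-C_d .
\]
Restoring the first and the last block costs at most $4bK$. The case $m\le2$ is trivial with $C\ge4b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
Assume (i), and let $\delta<\min(1,\gamma/4)$. Take $\beta$ and $K_0$ from Theorem~\ref{t:AP}. Choose $K\ge\max(K_0,1/\delta)$ such that $R(K)\le\beta\delta K/8$ and the supremum in \eqref{e:gap} is at most $\beta/4$. For two consecutive blocks $W,\widetilde W$ of length $K$, the random variable $\log\|W\|+\log\|\widetilde W\|-\log\|\widetilde WW\|$ is non-negative and has mean at most $R(K)$. By Markov's inequality, with probability at least $1-\beta/2$ these blocks satisfy \eqref{e:AP} with the stronger constants $e^{\gamma K}$ and $e^{-\delta K/2}$.

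By the coupling estimate, for small $\eps$ every $\eps$-close sequence $(\mu_i')$ satisfies the hypotheses of Theorem~\ref{t:AP}, starting from any index $a$. Moreover, the expected log-norm of each block differs from the unperturbed one by at most $1\le\delta K$. Let $S$ be the sum of the expected log-norms of the complete unperturbed blocks in $(a,a+n]$. Theorem~\ref{t:AP} and \eqref{e:L1} yield
\[
\E\bigl|\log\|T'_{(a,a+n]}\|-S\bigr|\le3\delta n+O(\sqrt n),
\]
uniformly in $a$ and $(\mu_i')$. The same bound holds for $(\mu_i)$, so $|L_{(a,a+n]}-S|\le3\delta n+O(\sqrt n)$. As $\delta$ is arbitrarily small, (ii) follows.

Conversely, assume (ii), and take $\eps$ and $n_0$ for a given $\delta$. Let $U$ be uniformly distributed in a ball around the identity matrix, so small that replacing $A_i$ by $U_0A_i$, for any $U_0$ in this ball, moves $\mu_i$ by less than $\eps$. For unit vectors $u,v$, the random variable $\langle v,Uu\rangle$ has a density that is bounded uniformly in $u,v$. Hence there is $C(\eps)$ such that, for all invertible $W,\widetilde W$,
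\[
\E\log\|\widetilde WUW\|\ge\log\|\widetilde W\|+\log\|W\|-C(\eps).
\]
By Fubini's theorem, for any $a$ and $K$ there is a deterministic $U_0$ such that replacing $A_{a+K}$ by $U_0A_{a+K}$ gives
\[
\E\log\|T'_{(a,a+2K]}\|\ge L_{(a,a+K]}+L_{(a+K,a+2K]}-C(\eps).
\]
By (ii), $R(K)\le2\delta K+C(\eps)$ for $2K\ge n_0$. Thus $R(K)/K\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $S_r=\log\|\wedge^rT_n\|=\sum_{l\le r}\log s_l(T_n)$ and $\ell_r=\sum_{l\le r}\lambda_l(\mu)$, with $S_0=\ell_0=0$. It suffices to show that $\E|S_r-n\ell_r|\le\delta n$ for every $r$, once $\eps$ is small and $n$ is large.

Suppose first that $1\le r<d$ and $\lambda_r(\mu)>\lambda_{r+1}(\mu)$. The image of $\mu$ under $\wedge^r$ has a simple top exponent, equal to $\ell_r$. A single measure is a tame set, and by Theorem~\ref{t:FK} the corresponding constant sequence satisfies \eqref{e:gap} and condition (i) of Theorem~\ref{t:crit}. The map $\wedge^r$ is locally Lipschitz, so condition (ii) gives the required bound. For $r=0$ there is nothing to prove, and for $r=d$ the bound follows from the scalar LLN. Call all these values of $r$ \emph{gap indices}.

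Any other $r$ lies between two consecutive gap indices $r'<r''$. On $[r',r'']$ the function $r\mapsto\ell_r$ is linear and the function $r\mapsto S_r$ is concave. So the bounds at $r'$ and $r''$ control the negative part of $S_r-n\ell_r$. To control the positive part, choose $K$ such that $\E\log\|\wedge^rT_K\|<(\ell_r+\delta)K$ for the constant sequence $\mu$. By the coupling estimate, the same inequality holds for all blocks of length $K$ when $\eps$ is small. Submultiplicativity and the scalar LLN then give $\E\max(0,S_r-n\ell_r)\le\delta n+O(\sqrt n)$. As $\delta$ is arbitrary, the first claim follows.

For the last claim, discard the finitely many indices $i$ up to the last one with $\dist(\mu_i,\mu)\ge\eps$. This changes each $\log s_r(T_n)$ by a bounded amount.
\end{proof}

\section{Slowly varying distributions}\label{s:slow}

For a general compact set $\mK$, the constant $c$ in Proposition~\ref{p:avoid} need not be uniform. To prove Theorem~\ref{t:slow} we will use blocks of different lengths, and cones that can be passed from one block to the next.

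\subsection{Adapted cones}

We recall two standard facts; see \cite{FKi,He,Vi}. The Lyapunov exponents of $\mu\in\mP$, counted with multiplicity, are those on any invariant subspace together with those on the quotient. There is a largest invariant subspace $E(\mu)$, possibly zero, on which the top exponent is smaller than $\lambda_1(\mu)$, and for every $z\notin E(\mu)$ the iid products satisfy $\frac1n\log|T_nz|\to\lambda_1(\mu)$ almost surely.

Let $E^*(\mu)$ be the corresponding subspace for the law of the transposed matrix, which has the same exponents. Put $F(\mu)=E^*(\mu)^\perp$. This subspace is $\mu$-invariant, and the top exponent on $\R^d/F(\mu)$ is smaller than $\lambda_1(\mu)$. Hence $F(\mu)\not\subset E(\mu)$.

Call a cone \emph{adapted} to $\mu$ if it is closed in $\R^d\setminus\{0\}$, it is disjoint from $E(\mu)$, and its interior meets $F(\mu)$.

\begin{lemma}\label{l:open}
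If $\lambda_1(\mu)>\lambda_2(\mu)$, then some cone is adapted to all measures in a neighborhood of $\mu$.
\end{lemma}

\begin{proof}
Take $v\in F(\mu)\setminus E(\mu)$, and let $\mC$ be the cone generated by a closed ball around $v$ that misses $E(\mu)$. It suffices to show that every sequence $\nu_k\to\mu$ has a subsequence to whose terms $\mC$ is adapted. We may assume that $E(\nu_k)\to E_\infty$ and $E^*(\nu_k)\to E^*_\infty$.

The subspace $E_\infty$ is $\mu$-invariant. Identify the quotients $\R^d/E(\nu_k)$ with $\R^d/E_\infty$ by means of orthogonal maps tending to the identity. The induced measures then converge, and their top exponents are $\lambda_1(\nu_k)$. By Theorem~\ref{t:main}, the top exponent of $\mu$ on $\R^d/E_\infty$ equals $\lambda_1(\mu)$. As this exponent is simple, it does not occur on $E_\infty$, so $E_\infty\subset E(\mu)$. In the same way $E^*_\infty\subset E^*(\mu)$, that is, $\lim F(\nu_k)\supset F(\mu)\ni v$. Hence $\mC$ is adapted to $\nu_k$ for large $k$.
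\end{proof}

\begin{lemma}\label{l:block}
Let $\lambda_1(\mu)>\lambda_2(\mu)$, let $\mC,\mC'$ be adapted to $\mu$, and let $\delta,\beta>0$, $b\ge1$. For every large $K$ there is $\eps>0$ such that if $\dist(\mu_i,\mu)<\eps$ for $i\le K$, then $e^{-(\lambda_1(\mu)-\delta)K}T_K$ satisfies $\mathbf C(\mC,\mC',\beta,3bK)$.
\end{lemma}

\begin{proof}
First consider iid products with law $\mu$. We claim that if $z_K\to z\notin E(\mu)$ and $f_K\to f\notin E^*(\mu)$, then
\begin{equation}\label{e:coef}
\tfrac1K\log|\langle f_K,T_Kz_K\rangle|\to\lambda_1(\mu)\quad\text{in probability.}
\end{equation}
Write $T_K/\|T_K\|=u_Kv_K^T+N_K$, where $u_K,v_K$ are the top singular vectors; then $N_K\to0$ almost surely. By the Oseledets theorem, the line spanned by $v_K$ converges almost surely to the orthogonal complement of the hyperplane of vectors whose growth rate is smaller than $\lambda_1(\mu)$. Almost surely $z$ is not in this hyperplane, so $|\langle v_K,z_K\rangle|$ has a positive limit. The matrix $T_K^T$ is distributed as a product of $K$ iid transposed matrices. Hence, by the same argument, $|\langle u_K,f_K\rangle|$ converges in law to a positive random variable. Together with Theorem~\ref{t:FK}, this proves \eqref{e:coef}.

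Choose a unit vector $v\in F(\mu)$ and $t>1$ such that $\mC'$ contains the ball of radius $1/t$ around $v$. The compact set $\mathcal F=\{f:\ |f|\le t,\ \langle f,v\rangle\ge1\}$ is disjoint from $E^*(\mu)$. By \eqref{e:coef} and compactness, for large $K$,
\[
\Prob\bigl(|\langle f,T_Kz\rangle|<2e^{(\lambda_1(\mu)-\delta)K}\bigr)\le\beta/2
\]
for all $f\in\mathcal F$ and all unit vectors $z\in\mC$. By the coupling estimate, for small $\eps$ the perturbed products satisfy the same bound, without the factor $2$ and with $\beta$ in place of $\beta/2$.

Finally, let $q\ge|\cdot|$ on $\mC'$. Lemma~\ref{l:ball} gives $q^{[t]}(v)\ge1$. By the Hahn--Banach theorem, there is $f\in\mathcal F$ with $|\langle f,\cdot\rangle|\le q^{[t]}$. Since $q^{[t]}\le q^{[e^{3bK}]}$ for large $K$, the cone condition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t:slow}}

Passing to the $r$-th exterior power, we may assume that $r=1$. Let $\mK\subset\mP_b$ and $\delta<1$. Put $\eta=\delta/(3b(d+3))$, and take $M$ from Proposition~\ref{p:step}. By Lemma~\ref{l:open} and compactness, there are $\varrho>0$ and a finite list of cones such that, for each $\nu\in\mK$, some cone $\mC(\nu)$ from the list is adapted to all measures in $\mK$ within distance $2\varrho$ of $\nu$.

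For each $\nu\in\mK$, apply Proposition~\ref{p:avoid} to the tame set $\{\nu\}$ to obtain a constant $c(\nu)$. Then use Lemma~\ref{l:block} and Theorems~\ref{t:FK} and~\ref{t:main} to choose $K=K(\nu)$ and $\eps(\nu)<\varrho$ such that the following holds. For any product $W$ of $K$ independent matrices whose laws lie in $\mK$ and are $\eps(\nu)$-close to $\nu$:
\begin{enumerate}[(a)]
\item the matrix $e^{-(\lambda_1(\nu)-\delta)K}W$ satisfies the assumptions of Proposition~\ref{p:step} with $c=c(\nu)$ and $\Lambda=3bK$, for every pair of listed cones adapted to $\nu$;
\item $|\E\log\|W\|-K\lambda_1(\nu)|\le\delta K$, and the top exponent of each of these laws differs from $\lambda_1(\nu)$ by at most $\delta$.
\end{enumerate}
Cover $\mK$ by finitely many balls with centers $\nu$ and radii $\eps(\nu)/2$. Choose $\eps$ such that $\eps K(\nu)<\eps(\nu)/2$ for each of these centers.

Given the sequence $(\mu_i)$, define blocks $W_1,W_2,\dots$ inductively. If the $j$-th block starts at the index $a+1$, choose a center $\nu_j$ whose ball contains $\mu_{a+1}$, and let the block have length $K_j=K(\nu_j)$. Then $\mu_{a+1},\dots,\mu_{a+K_j+1}$ are all $\eps(\nu_j)$-close to $\nu_j$. In particular, $\dist(\nu_j,\nu_{j+1})<2\varrho$, so both $\mC(\nu_j)$ and $\mC(\nu_{j+1})$ are adapted to $\nu_j$.

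The parameter $\eta$ is the same for all blocks. Therefore (a) and Corollary~\ref{c:cone} give
\[
\E\log\|W_m\cdots W_1\|\ge\sum_{j\le m}K_j\bigl(\lambda_1(\nu_j)-2\delta\bigr)-C_d .
\]
The lengths $K_j$ are bounded. Combining the last inequality with (b) and \eqref{e:L1}, we obtain
\[
\E\Bigl|\log\|T_n\|-\sum_{i\le n}\lambda_1(\mu_i)\Bigr|\le5\delta n+O(\sqrt n),
\]
uniformly over the sequences in question. Since $\delta$ is arbitrary, the theorem follows.\qed

\section{Avoidance of hyperplanes: proof of Proposition~\ref{p:avoid}}\label{s:avoid}

We deduce the proposition from a Remez-type inequality for matrix coefficients. By a \emph{word} we mean any choice of the factors from the supports of their laws.

\begin{lemma}\label{l:remez}
Let $B_1,\dots,B_K$ be independent random operators on $\R^N$ with $\|B_k^{\pm1}\|\le e^b$, where $b\ge1$. Assume that for some $c\in(0,1]$, all $k$, and all linear functionals $\ell$ on the space of operators,
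\begin{equation}\label{e:one}
\Prob\Bigl(|\ell(B_k)|\ge c\max_{\supp B_k}|\ell|\Bigr)\ge c .
\end{equation}
For every $C>0$ there are $C',c'>0$, depending only on $N,b,c,C$, with the following property. If $x_0$ is a unit vector, $f$ is a unit linear functional, and $|f(B_K\cdots B_1x_0)|\ge e^{-CK}$ for some word, then
\[
\Prob\bigl(|f(B_K\cdots B_1x_0)|>e^{-C'K}\bigr)>c' .
\]
\end{lemma}

\begin{proof}
Put $x_k=B_k\cdots B_1x_0$ and $Y=C'K$, where $C'\ge b$ will be chosen large. The constants $C_1,C_2,\dots$ below depend only on $N,b,c$. The plan is to enclose the typical values of $x_k$ in convex bodies, and then to show that no word can take $x_0$ far outside the last of these bodies.

\smallskip
\noindent\textbf{Step 1: the bodies.}
For an integer $r\ge0$, put $\alpha_r=\frac12(c/N)^r$. Call a linear functional $\varphi$ \emph{$(k,r)$-admissible} if
\[
\|\varphi\|\le e^Y\qquad\text{and}\qquad\Prob(|\varphi(x_k)|>1)\le\alpha_r .
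\]
These functionals form a compact set that contains the ball of radius $e^{-bK}$. Let $F(k,r)$ be the set of $y$ such that $|\varphi(y)|\le1$ for all $(k,r)$-admissible $\varphi$. It is a symmetric convex body lying between the balls of radii $e^{-Y}$ and $e^{bK}$. It increases with $r$, and $x_0\in F(0,r)$. We need three further properties:
\begin{enumerate}[(a)]
\item $\Prob(x_k\notin N\cdot F(k,r))\le N\alpha_r$;
\item $B\,F(k,r)\subset c^{-1}e^b\,F(k+1,r+1)$ for every $B\in\supp B_{k+1}$;
\item if $k\le k'$, then $T\,F(k,r)\subset Ne^{bK}F(k',r+1)$ for some $T$ with $\|T^{\pm1}\|\le e^{bK}$.
\end{enumerate}

For (a), choose $N$ admissible functionals whose determinant has maximal absolute value. By Cramer's rule, every admissible functional is a combination of these with coefficients in $[-1,1]$. Now take a union bound.

For (b), let $\varphi$ be $(k+1,r+1)$-admissible. If $|\varphi(Bx_k)|>1/c$, then by \eqref{e:one} the conditional probability that $|\varphi(x_{k+1})|>1$ is at least $c$. Hence $\Prob(|\varphi(Bx_k)|>1/c)\le\alpha_{r+1}/c\le\alpha_r$, and $ce^{-b}\varphi\circ B$ is $(k,r)$-admissible.

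For (c), by (a) and Fubini's theorem there is a value $T$ of $B_{k'}\cdots B_{k+1}$ such that $\Prob(Tx_k\notin N\cdot F(k',r+1))\le\alpha_r$. Then $N^{-1}e^{-bK}\varphi\circ T$ is $(k,r)$-admissible whenever $\varphi$ is $(k',r+1)$-admissible.

\smallskip
\noindent\textbf{Step 2: a choice of levels.}
The numbers $v(k,r)=\log\vol F(k,r)$ lie in an interval of length $2NY$. By (c),
\begin{equation}\label{e:vol}
v(k',r+1)\ge v(k,r)-C_1K\qquad\text{for }k\le k' .
\end{equation}
Call $(k,r)$ \emph{stable} if $v(k,r+1)-v(k,r)\le Y/(4N)$. In that case
\begin{equation}\label{e:stable}
F(k,r+1)\subset C_2\,e^{Y/(4N)}F(k,r).
\end{equation}
Indeed, if $F$ is a symmetric convex body and $y\notin tF$, then the convex hull of $F\cup\{\pm y\}$ has volume at least $t\vol F/C_2$, as one sees by comparing $F$ with its John ellipsoid.

Put $r_{-1}=0$, and let $r_k$ be the smallest even $r\ge r_{k-1}$ such that $(k,r)$ is stable. Suppose that in this process a pair $(k,r)$ is rejected as unstable. Then for all $k'\ge k$, by \eqref{e:vol},
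\[
v(k',r+2)\ge v(k,r+1)-C_1K\ge v(k,r)+Y/(8N),
\]
provided that $C'\ge8NC_1$. So there are at most $16N^2+1$ rejections in total. Thus all $r_k$ are defined, and $r_k\le r_*:=32N^2+2$.

Let $\mE_k$ be the John ellipsoid of $F(k,r_k)$, so that $\mE_k\subset F(k,r_k)\subset\sqrt N\mE_k$. Denote its semi-axes by $a_1(k)\ge\dots\ge a_N(k)$. Since $r_k$ is non-decreasing, (b), (c) and \eqref{e:stable} show that, with $\Gamma=e^{Y/(4N)+C_3K}$,
\begin{equation}\label{e:ell}
B\,\mE_{k-1}\subset\Gamma\mE_k\ \ \text{for } B\in\supp B_k,\qquad a_i(k)\le\Gamma a_i(k')\ \ \text{for } k\le k' .
\end{equation}

\smallskip
\noindent\textbf{Step 3: arbitrary words.}
Iterating the inclusion in \eqref{e:ell} would cost $\Gamma^K$. We show that only a bounded power of $\Gamma$ is lost. Fix a word, and at each time $k$ use orthonormal coordinates along the axes of $\mE_k$. The entries of the $k$-th factor then satisfy
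\[
|B^{(k)}_{ij}|\le e^b,\qquad|B^{(k)}_{ij}|\,a_j(k-1)\le\Gamma a_i(k).
\]
Each coordinate of $x_K$ is a sum over $N^K$ paths of indices $i_0,\dots,i_K$. For one such path, put
\[
w_k=\frac{|(x_0)_{i_0}|}{a_{i_k}(k)}\prod_{l=1}^k\bigl|B^{(l)}_{i_li_{l-1}}\bigr| .
\]
Then $w_0\le\sqrt N$ and $w_{k+1}\le\Gamma w_k$. Moreover, if $k\le k'$ and $i_{k'}\le i_k$, then $a_{i_{k'}}(k')\ge a_{i_k}(k')\ge a_{i_k}(k)/\Gamma$, so that
\[
w_{k'}\le e^{b(k'-k)}\,\Gamma w_k .
\]
Starting from $k=0$, jump to the last time $k'\ge k$ with $i_{k'}\le i_k$. If $k'<K$, make one more step, and repeat from $k'+1$. The index at which a round starts increases strictly, so there are at most $N$ rounds. Hence $w_K\le\sqrt Ne^{bK}\Gamma^{2N}$. Summing over the paths, we conclude that for every word
\[
x_K\in e^{C_4K+Y/2}\,F(K,r_K).
\]

Suppose now that $\Prob(|f(x_K)|>e^{-Y})\le c':=\alpha_{r_*}$. Then $e^Yf$ is $(K,r_K)$-admissible, so $|f(x_K)|\le e^{C_4K-Y/2}$ for every word. This contradicts the assumption of the lemma once $C'>2(C+C_4)$.
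\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:avoid}]
First let $\mu_1,\dots,\mu_K\in\mT$ and $W=T_K$. Fix $W_0$, $z$ and hyperplanes $H_k=\ker f_k$ as in the avoidance condition, with $\|f_k\|=1$, and put $y=W_0z/|W_0z|$. The adjugate matrix $\adj W=\adj A_1\cdots\adj A_K$ is a scalar multiple of $W^{-1}$, and $\|(\adj A_i)^{\pm1}\|\le e^{db}$. On $(\R^d)^{\otimes M}$, consider
\[
B_k=(\adj A_{K+1-k})^{\otimes M},\qquad x_0=y^{\otimes M},\qquad f=f_1\otimes\dots\otimes f_M .
\]
A linear functional of $B_k$ is a polynomial of degree at most $M(d-1)$ in the entries of $A_{K+1-k}$, so tameness gives \eqref{e:one}. We have
\[
f(B_K\cdots B_1x_0)=\prod_{k=1}^Mf_k\bigl((\adj W)y\bigr).
\]
For a word with product $W_0$, the vector $(\adj W_0)y$ is a multiple of $z$ of length at least $e^{-dbK}$. Since $\rho(z,H_k)\ge e^{-6bK}$, the product above is then at least $e^{-M(d+6)bK}$ in absolute value.

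By Lemma~\ref{l:remez}, with probability at least $c'$ this product exceeds $e^{-C'K}$ in absolute value, where $c'$ and $C'$ depend only on $\mT$, $b$ and $M$. As $|(\adj W)y|\le e^{dbK}$, on this event
\[
\rho(W^{-1}W_0z,H_k)\ge e^{-(C'+Mdb)K}\qquad\text{for all }k .
\]

Now let $W'$ be a product of $K$ independent matrices whose laws are $\eps$-close to $\mu_1,\dots,\mu_K$, and let $W_0'\in\supp W'$. By the coupling estimate, we can choose $W_0\in\supp W$ and couple $W$ with $W'$ so that the angle between $W'^{-1}W_0'z$ and $W^{-1}W_0z$ tends to zero in probability as $\eps\to0$. For fixed $K$, this convergence is uniform in all the data. So for small $\eps$, with probability at least $c'/2$,
\[
\rho(W'^{-1}W_0'z,H_k)\ge\tfrac12e^{-(C'+Mdb)K}\qquad\text{for all }k .
\]
This is $\mathbf A(M,c,3bK)$ with a constant $c$ that does not depend on $K$.
\end{proof}

\section{Examples}\label{s:examples}

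We finish with three examples concerning the form of the statements. Put $D=\diag(2,\frac12)$. The first example adapts the mechanism used in \cite{BV} to produce discontinuities for H\"older cocycles. It shows that the strong LLN of \cite{GK} can fail under the assumptions of Theorem~\ref{t:main}.

\begin{example}\label{ex:as}
Let $\mu=\frac23\delta_D+\frac13\delta_{D^{-1}}$, so that $\lambda_1(\mu)=\frac13\log2$. There is a sequence $\mu_i\to\mu$ of two-point measures on $\mathrm{SL}(2,\R)$ such that almost surely
\[
\liminf_{n\to\infty}\frac1n\log\|T_n\|=0 .
\]
\end{example}

\begin{proof}
For $k\ge3$, put $n_k=k!$, $m_k=\lfloor\log_3k\rfloor$ and $t_k=2^{-m_k}$. Take iid matrices with law $\mu$. Multiply the ones with indices $n_k$ and $n_k+m_k$ on the left by $\left(\begin{smallmatrix}1&0\\t_k&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&-t_k\\0&1\end{smallmatrix}\right)$ respectively. The resulting laws converge to $\mu$.

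With probability $3^{-m_k}\ge1/k$, the original matrices with indices in $(n_k,n_k+m_k]$ are all equal to $D^{-1}$. These events are independent, so almost surely infinitely many of them occur. On the $k$-th event, the product contains the factor
\[
Q_k=\begin{pmatrix}1&-t_k\\0&1\end{pmatrix}D^{-m_k}\begin{pmatrix}1&0\\t_k&1\end{pmatrix}=\begin{pmatrix}0&-1\\1&2^{m_k}\end{pmatrix},
\]
and $T_{2n_k}=D^{S'}Q_kD^{S}\,T_{n_{k-1}+m_{k-1}}$. By the scalar strong LLN, both $S$ and $S'$ are $n_k/3+o(n_k)$. The non-zero entries of $D^{S'}Q_kD^S$ have absolute values $2^{\pm(S-S')}$ and $2^{m_k-S-S'}$. Since $n_{k-1}+m_{k-1}=o(n_k)$, we get $\log\|T_{2n_k}\|=o(n_k)$ along these values of $k$.
\end{proof}

\begin{example}[Kifer \cite{Ki}]
Let $J$ be the rotation by $\pi/2$, and let $\mu_p=(1-p)\delta_D+p\,\delta_J$. Then $\lambda_1(\mu_p)=0$ for $p>0$, while $\lambda_1(\delta_D)=\log2$. So weak closeness alone is not enough in Theorem~\ref{t:main}. Moreover, fix $\delta<\frac12\log2$, $\beta$ and $K$. For small $p$, the hypothesis \eqref{e:AP} holds with probability at least $1-\beta$, but the conclusion of Theorem~\ref{t:AP} fails for large $m$. Thus tameness cannot be replaced by a bound on the norms.
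\end{example}

\begin{example}
Let $\mu(t)$ be the Dirac measure at $\diag(e^{2t-1},e^{1-2t})$, $t\in[0,1]$, and let $A_i$ have law $\mu(i/n)$. The products $T_n$ are bounded, whereas $\int_0^1\lambda_1(\mu(t))\,dt=\frac12$. So Theorem~\ref{t:slow} can fail when the gap closes at a single point of the path.
\end{example}

\begin{thebibliography}{GKM}

\bibitem[AG]{AG} R.~Aoun, Y.~Guivarc'h, Random matrix products when the top Lyapunov exponent is simple, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem[AEV]{AEV} A.~Avila, A.~Eskin, M.~Viana, Continuity of the Lyapunov exponents of random matrix products, arXiv:2305.06009.

\bibitem[Ba]{Ba} P.~G.~Barrientos, Pointwise H\"older continuity of Lyapunov exponents of random matrix products, arXiv:2610.12698.

\bibitem[BM]{BM} P.~G.~Barrientos, D.~Malicet, Limit theorems for random matrix products with a simple top Lyapunov exponent, arXiv:2610.12678.

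\bibitem[BDQ]{BDQ} S.~Bednarski, J.~DeWitt, A.~Quas, Effective gaps between singular values of non-stationary matrix products subject to non-degenerate noise, arXiv:2507.04058.

\bibitem[BV]{BV} C.~Bocker-Neto, M.~Viana, Continuity of Lyapunov exponents for random two-dimensional matrices, \emph{Ergodic Theory Dynam. Systems} 37 (2017).

\bibitem[DK]{DK} P.~Duarte, S.~Klein, \emph{Lyapunov exponents of linear cocycles: continuity via large deviations}, Atlantis Press, 2016.

\bibitem[Fo]{Fo} J.~Forster, A linear lower bound on the unbounded error probabilistic communication complexity, \emph{J. Comput. System Sci.} 65 (2002).

\bibitem[FGQ]{FGQ} G.~Froyland, C.~Gonz\'alez-Tokman, A.~Quas, Stochastic stability of Lyapunov exponents and Oseledets splittings for semi-invertible matrix cocycles, \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem[FKe]{FKe} H.~Furstenberg, H.~Kesten, Products of random matrices, \emph{Ann. Math. Statist.} 31 (1960).

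\bibitem[FKi]{FKi} H.~Furstenberg, Y.~Kifer, Random matrix products and measures on projective spaces, \emph{Israel J. Math.} 46 (1983).

\bibitem[Go]{Go} I.~Goldsheid, Exponential growth of products of non-stationary Markov-dependent matrices, arXiv:2008.11050.

\bibitem[GS]{GS} M.~Goldstein, W.~Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} 154 (2001).

\bibitem[GK]{GK} A.~Gorodetski, V.~Kleptsyn, Non-stationary version of Furstenberg Theorem on random matrix products, arXiv:2210.03805.

\bibitem[GKM]{GKM} A.~Gorodetski, V.~Kleptsyn, G.~Monakov, Central Limit Theorem for non-stationary random products of $\mathrm{SL}(2,\R)$ matrices, arXiv:2411.12003.

\bibitem[Ha]{Ha} Y.~Hafouta, Limit theorems for inhomogeneous random walks on $GL(d,\R)$, arXiv:2512.18494.

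\bibitem[HW]{HW} D.~Haussler, E.~Welzl, $\eps$-nets and simplex range queries, \emph{Discrete Comput. Geom.} 2 (1987).

\bibitem[He]{He} H.~Hennion, Loi des grands nombres et perturbations pour des produits r\'eductibles de matrices al\'eatoires ind\'ependantes, \emph{Z. Wahrsch. Verw. Gebiete} 67 (1984).

\bibitem[Ki]{Ki} Y.~Kifer, Perturbations of random matrix products, \emph{Z. Wahrsch. Verw. Gebiete} 61 (1982).

\bibitem[LY]{LY} F.~Ledrappier, L.-S.~Young, Stability of Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 11 (1991).

\bibitem[Ma]{Ma} J.~Matou\v sek, \emph{Lectures on discrete geometry}, Springer, 2002.

\bibitem[Ro]{Ro} R.~T.~Rockafellar, The elementary vectors of a subspace of $\R^N$, in \emph{Combinatorial Mathematics and its Applications}, Univ. North Carolina Press, 1969.

\bibitem[SW]{SW} C.~Sch\"utt, E.~Werner, The convex floating body, \emph{Math. Scand.} 66 (1990).

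\bibitem[TV]{TV} E.~H.~Y.~Tall, M.~Viana, Moduli of continuity for the Lyapunov exponents of random $\GL(2)$-cocycles, \emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem[Ty]{Ty} D.~E.~Tyler, A distribution-free $M$-estimator of multivariate scatter, \emph{Ann. Statist.} 15 (1987).

\bibitem[Vi]{Vi} M.~Viana, \emph{Lectures on Lyapunov exponents}, Cambridge Univ. Press, 2014.

\end{thebibliography}

\end{document}
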